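\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, natbib}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\hk}{h_{\rm Kr}}
\newcommand{\hp}{h_{\rm Pa}}
\newcommand{\ho}{h_{\rm Po}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Null flows and entropy]{Null flows, long excursions and the
entropies of Krengel and Parry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textup{2020} {\it Mathematics Subject Classification},
Primary 37A35, 37A40; Secondary 60G10, 60G52, 60G55.}

\begin{abstract}
\noindent
Krengel and Parry each extended the Kolmogorov-Sinai entropy to
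conservative maps preserving an infinite measure. Whether the two
extensions agree is a problem that goes back to 1969. We show that they
do not: a null flow can store its past in the lengths of its
excursions, in a form that can be read from every set of finite
positive measure. The Parry entropies of an ergodic map and of its
inverse can be any two numbers not exceeding the Krengel entropy, even
when the latter equals the Poisson entropy. A logarithmic moment of the
return time is the exact moment condition that excludes such examples.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $\phi$ be an invertible, conservative and ergodic measure
preserving map of a nonatomic standard $\sigma$-finite measure space
$(E,m)$. The flow $(\phi^n,\, n\in\ZZ)$ is {\it positive} if
$m(E)<\infty$ and {\it null} otherwise. The Kolmogorov-Sinai entropy
$h$ of a positive flow is both the growth rate of the number of typical
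names and the amount of information lost in one step. For null flows
these two descriptions lead to different definitions.
\cite{krengel:1967} put
\begin{equation}\label{e:krengel}
\hk(\phi)=m(A)\,h(\phi_A),
\end{equation}
where $0<m(A)<\infty$ and $\phi_A$ is the first return map on $A$,
equipped with the normalized measure $m_A$. The value does not depend
on $A$. \cite{parry:1969} put
\begin{equation}\label{e:parry}
\hp(\phi)=\sup_{\CC} H(\CC\mid\phi^{-1}\CC).
\end{equation}
The supremum is over the sub-$\sigma$-fields $\CC$ on which $m$ is
$\sigma$-finite and which satisfy $\phi^{-1}\CC\subset\CC$; we call
them {\it admissible}. A third notion, due to Roy, is the Poisson
entropy $\ho(\phi)$. It is the Kolmogorov-Sinai entropy of the Poisson
suspension, that is, of the action of $\phi$ on a Poisson random
measure with mean measure $m$.

\cite{parry:1969} proved that $\hp\le\hk$, with equality if $\phi$ is
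{\it quasi-finite}, which means that the return time to some set $A$ as
above has finite entropy. \cite{jmrr:2010} proved that $\hp\le\ho$, and
that all three entropies agree for quasi-finite maps and for maps of
rank one. There are maps that are not quasi-finite
(\cite{aaronson:park:2009}), and \cite{janvresse:delarue:2012}
constructed one with $\hp=\hk=0<\ho$. The original question, whether
(\ref{e:krengel}) and (\ref{e:parry}) always coincide, has to our
knowledge remained open; see \cite{janvresse:delarue:2012} and the
survey of \cite{danilenko:silva:2008}.

Positive and null flows are also studied by
\cite{samorodnitsky:2005}, who showed that a stationary symmetric
stable process is ergodic exactly when the underlying flow is null. Our
proofs use two ideas. The first is that a conservative null
flow, unlike a positive one, has large sets with many disjoint
translates, and so can spend very long times away from a set of finite
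measure. The second is that an independently scattered random measure
turns this disjointness into independence. Here the first idea is used
to lower the Parry entropy. Once in $L$ returns the flow makes an
excursion of length exponential in $L$, and the length spells out what
happened during those returns. The second idea is used to compute the
Poisson entropy of the resulting flows.

The answer to the question is negative. We prove that every ergodic
automorphism of a nonatomic probability space is a first return map of
a flow with Parry entropy zero, and that a generic return time has this
effect (Theorem \ref{t:generic}). We then find all the possible values:
whenever $a,a',b\in[0,\infty]$ and $\max(a,a')\le b$, there is a null
flow with
\begin{equation}\label{e:values}
\hp(\phi)=a,\qquad \hp(\phi^{-1})=a',\qquad \hk(\phi)=\ho(\phi)=b
\end{equation}
(Theorem \ref{t:values}). Thus Parry entropy is not even invariant
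under time reversal. The examples can be made to satisfy any given
moment condition that does not force the logarithm of the return time
to be integrable (Corollary \ref{c:moment}).

Storing the name of a long orbit segment at a rarely visited place is
an old device. It underlies Rokhlin's countable one-sided generators
(see \cite{parry:1969}), the finite one-sided generators that
\cite{krengel:1970} found for null flows, and the bilaterally
deterministic generators of \cite{ornstein:weiss:1975}. Towers with
rare and very long columns are also used by \cite{aaronson:park:2009}
and \cite{janvresse:delarue:2012}. Because of the supremum in
(\ref{e:parry}), one deterministic generator is of no use for our
purpose. What we need, and prove, is that the stored name is available
to {\it every} admissible $\sigma$-field.

Sets and $\sigma$-fields are identified modulo sets of measure zero.
For standard facts on entropy in probability spaces we refer to
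\cite{parry:1969} and \cite{downarowicz:2011}, and for infinite
invariant measures to \cite{aaronson:1997}.

Section \ref{s:parry} contains the basic estimate on Parry entropy and
the solution of the problem. Section \ref{s:poisson} computes the
Poisson entropy and establishes (\ref{e:values}). Examples, including
one concerning stable processes, are in Section \ref{s:examples}.

\section{Parry entropy of null flows: excursions that record the past}
\label{s:parry}

Let $S$ be an ergodic automorphism of a nonatomic standard probability
space $(Y,\nu)$. A {\it roof} is a measurable function
$r:Y\to\{1,2,\ldots\}$. The {\it tower} over $S$ with roof $r$ is the
set $E=\{(y,l):\,0\le l<r(y)\}$, with the product of $\nu$ and the
counting measure, and with the map
$$
\phi(y,l)=\begin{cases}(y,l+1)&\text{if } l+1<r(y),\\
(Sy,0)&\text{if } l+1=r(y).\end{cases}
$$
The points $(y,l)$ with a given $y$ form the {\it column} over $y$. We
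identify $Y$ with $Y\times\{0\}$, so that $\phi_Y=S$ and
$\hk(\phi)=h(S)$. The flow is null if and only if
$\int r\,d\nu=\infty$. The inverse $\phi^{-1}$ is isomorphic to the
tower over $S^{-1}$ with roof $r\circ S^{-1}$. We write
$r_i=\sum_{0\le j<i}r\circ S^j$.

The following lemma is essentially contained in the work of Krengel and
Parry. We include the short proof.

\begin{lemma}\label{l:induce}
(i) Let $\CC$ be admissible, let $A\in\CC$ with $0<m(A)<\infty$, and
let $\CC_A$ be the restriction of $\CC$ to $A$. Then
$$
H(\CC\mid\phi^{-1}\CC)=m(A)\,H_{m_A}(\CC_A\mid\phi_A^{-1}\CC_A).
$$

(ii) Let $\phi$ be a tower, and let $\DD$ be a $\sigma$-field on $Y$
such that $S^{-1}\DD\subset\DD$ and $r$ is $\DD$-measurable. Then
$\hp(\phi)\ge H_\nu(\DD\mid S^{-1}\DD)$.
\end{lemma}

\begin{proof}
(i) Let $C(x)$ be the atom of $\CC$ containing $x$, and $m_x$ the
conditional probability on it. The conditional information of $\CC$
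given $\phi^{-n}\CC$ is
$$
J_n(x)=-\log m_{\phi^nx}\bigl(\phi^nC(x)\bigr)\in[0,\infty].
$$
By definition $H(\CC\mid\phi^{-1}\CC)=\int J_1\,dm$, and by the chain
rule $J_n=\sum_{j<n}J_1\circ\phi^j$. The return time $\rho$ to $A$ is
$\CC$-measurable. Hence $\phi_A^{-1}\CC_A\subset\CC_A$, and
$\phi_A=\phi^{\rho(x)}$ on $C(x)$ for $x\in A$. The conditional
information of $\CC_A$ given $\phi_A^{-1}\CC_A$ is therefore
$J_{\rho(x)}(x)$. By Kac's formula its integral over $A$ with respect
to $m$ is $\int J_1\,dm$.

(ii) Let $\CC$ consist of the sets $C\subset E$ such that
$\{y:(y,l)\in C\}\in\DD$ for all $l$. The assumptions show that $\CC$
is admissible. Apply (i) with $A=Y$.
\end{proof}

We now describe the roofs that store the past. For a partition $\zeta$
of $Y$, let $\zeta^p(y)$ be the $\zeta$-name of
$(S^{-p}y,\ldots,S^{-1}y,y)$. Say that $r$ {\it records a finite
partition $\zeta$ with precision $k$} if there are integers
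$D\ge L\ge k$ and lists $\Lambda(G)$, $G=1,2,\ldots$, of at most $2L$
words each, with the following property. Put
$p=\lfloor\sqrt L\rfloor$. For all $y$ in a set of measure greater than
$1-1/k$ there is an integer $0\le i<2L$ such that
\begin{gather}
r_i(y)\le D\quad\text{and}\quad r_{L-1}(S^{i+1}y)\le D,\label{e:R1}\\
r(S^iy)\ \text{is a multiple of}\ 5D,\label{e:R2}\\
\zeta^p(y)\in\Lambda\bigl(r(S^iy)\bigr).\label{e:R3}
\end{gather}
In words, a long column lies ahead, it is surrounded by short ones, and
its height nearly determines the recent past. The property passes to
partitions coarser than $\zeta$.

An increasing sequence of finite partitions {\it generates} an
$S$-invariant $\sigma$-field $\YY$ if $\YY$ is the smallest
$S$-invariant $\sigma$-field containing them. Say that $r$ {\it records
$\YY$} if, for some such sequence $(\zeta_k)$, it records $\zeta_k$
with precision $k$ for every $k$. We write $h(S\mid\YY)$ for the
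entropy of $S$ relative to $\YY$.

\begin{theorem}\label{t:record}
(i) If $r$ records $\YY$, then $\hp(\phi)\le h(S\mid\YY)$.

(ii) If $r$ records the entire $\sigma$-field of $Y$, then every
admissible $\CC$ satisfies $\phi^{-1}\CC=\CC$, and the factor of $\phi$
defined by $\CC$ has Krengel entropy $h(S)$.
\end{theorem}

\begin{proof}
We may assume that $h_*=h(S\mid\YY)$ is finite. Let $\CC$ be
admissible, and take $A\in\CC$ with $\theta=m(A)\in(0,\infty)$. Let $P$
be any finite measurable partition of $A$, and let $P^{(n)}(x)$ be the
$P$-name of $(\phi_A^{-n}x,\ldots,\phi_A^{-1}x)$. Both parts will
follow from the estimate
\begin{equation}\label{e:main}
\liminf_{n\to\infty}\frac1n H_{m_A}\bigl(P^{(n)}\mid\CC_A\bigr)
\le\frac{h_*}{\theta}.
\end{equation}

Let $u(y)$ be the number of points of $A$ in the column over $y$, and
let $\eta(y)$ be the word of length $u(y)$ formed by their $P$-symbols,
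read upwards. Since $\int u\,d\nu=\theta<\infty$, the countable
partition $\eta$ of $Y$ satisfies
$$
H(\eta)\le H(u)+\theta\log|P|<\infty .
$$
By the Pinsker formula and martingale convergence,
$h(S,\eta\vee\zeta_j)-h(S,\zeta_j)$ decreases to
$h(S,\eta\mid\YY)\le h_*$. Fix $0<\epsilon<1$, and fix $\zeta=\zeta_j$
such that
\begin{equation}\label{e:zeta}
h(S,\eta\vee\zeta)-h(S,\zeta)<h_*+\epsilon .
\end{equation}
For each large $k$ the roof records $\zeta$ with precision $k$. Take
the corresponding $D,L,p,\Lambda$, and let
$n=\lfloor(1-\epsilon)\theta p\rfloor$.

Choose $x=(y,l)$ according to $m_A$, and call an event {\it typical} if
its probability tends to $1$ as $k\to\infty$. The law of $y$ has the
fixed density $u/\theta$ with respect to $\nu$, so events concerning
$y$ whose $\nu$-probability tends to $1$ are typical. Typically,
therefore, (\ref{e:R1})--(\ref{e:R3}) hold for some $i<2L$. Also,
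typically, $l\le D$ and $u(y)\le p$, and by the ergodic theorem
\begin{equation}\label{e:ergodic}
\sum_{j=1}^p u(S^{-j}y)\ge n,\qquad
\max_{t\le 3L}\Bigl|\sum_{0\le j<t}u(S^jy)-t\theta\Bigr|
<\frac{\theta L}{20}.
\end{equation}

We first show that $G=r(S^iy)$ can typically be read from $\CC$. Put
$K=\lceil\theta L/2\rceil$. For large $L$ the second inequality in
(\ref{e:ergodic}) gives
\begin{equation}\label{e:counts}
u(S^iy)<K\le\sum_{j=i+1}^{i+L-1}u(S^jy).
\end{equation}
Let $\tau(x)$ be the $K$th smallest integer $t>D$ such that
$\phi^tx\in A$. This function is $\CC$-measurable, because
$\phi^{-t}A\in\CC$ for $t\ge0$. The orbit of $x$ enters the column over
$S^iy$ at time $s=r_i(y)-l\in[-D,D]$. Every visit to $A$ at a time
$D<t<s+G$ takes place in that column, so by (\ref{e:counts}) there are
fewer than $K$ such visits. By (\ref{e:R1}) the next $L-1$ columns are
traversed within the interval $[s+G,s+G+D)$. They contain at least $K$
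visits, and $s+G>D$ by (\ref{e:R2}). It follows that
$$
G-D\le\tau(x)<G+2D .
$$
Thus, typically, $G$ is the multiple of $5D$ nearest to $\tau(x)$.

Next we count the names compatible with $G$. By (\ref{e:R3}) there are
at most $2L$ possibilities for $\zeta^p(y)$. Apply the Shannon-McMillan
theorem to $\zeta$ and to $\eta\vee\zeta$, both of which have finite
entropy. By (\ref{e:zeta}), the conditional $\nu$-probability of the
name $\eta^p(y)$ given the name $\zeta^p(y)$ is typically at least
$e^{-p(h_*+2\epsilon)}$. For each $\zeta$-name at most
$e^{p(h_*+2\epsilon)}$ $\eta$-names have this property. Finally, by the
first inequality in (\ref{e:ergodic}), $P^{(n)}(x)$ is determined by
$\eta^p(y)$ together with the number of points of $A$ below $x$ in its
column, and this number is less than $p$.

So $P^{(n)}(x)$ typically belongs to a $\CC$-measurable list of at most
$2Lp\,e^{p(h_*+2\epsilon)}$ words. By Fano's inequality,
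$$
H_{m_A}\bigl(P^{(n)}\mid\CC_A\bigr)\le
\log(4Lp)+p(h_*+2\epsilon)+o(1)\,n\log|P| .
$$
Divide by $n$, recall that $\log L=o(p)$, and let first $k\to\infty$
and then $\epsilon\to0$. This proves (\ref{e:main}).

(i) If $P$ is $\CC$-measurable, then the chain rule gives
$$
H_{m_A}\bigl(P^{(n)}\mid\CC_A\bigr)\ge
\sum_{j=1}^nH_{m_A}\bigl(\phi_A^jP\mid\phi_A^{j-1}\CC_A\bigr)
=n\,H_{m_A}\bigl(P\mid\phi_A^{-1}\CC_A\bigr).
$$
Use (\ref{e:main}), take the supremum over such $P$, and apply Lemma
\ref{l:induce}(i). We obtain $H(\CC\mid\phi^{-1}\CC)\le h_*$.

(ii) Here $h_*=0$, so $H(\CC\mid\phi^{-1}\CC)=0$ and
$\phi^{-1}\CC=\CC$. Now $\CC_A$ is $\phi_A$-invariant, and
(\ref{e:main}), which holds for all $P$, says that
$h(\phi_A\mid\CC_A)=0$. Hence $\phi_A$ has the same entropy as its
factor defined by $\CC_A$, and the claim follows from
(\ref{e:krengel}).
\end{proof}

The set of all roofs is a complete metric space under the distance
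$\nu(r\ne r')$. The next theorem, applied to any $S$ of positive
entropy, shows that the entropies of Krengel and Parry differ. We will
use a standard form of Rokhlin's lemma: for every $q$, an ergodic
automorphism of a nonatomic probability space admits a set whose return
time takes values in $\{q,q+1\}$.

\begin{theorem}\label{t:generic}
For every $S$ there is a dense $G_\delta$ set of roofs for which
$$
\hp(\phi)=\hp(\phi^{-1})=0,\qquad \hk(\phi)=h(S).
$$
\end{theorem}

\begin{proof}
Fix an increasing sequence $(\zeta_k)$ generating the $\sigma$-field of
$Y$, and let $U_k$ be the set of roofs that record $\zeta_k$ with
precision $k$. Conditions (\ref{e:R1})--(\ref{e:R3}) involve only the
values $r(S^jy)$ with $0\le j<3L$. Changing $r$ on a set of measure
$\delta$ thus affects a set of points $y$ of measure at most
$3L\delta$, and so $U_k$ is open.

To see that $U_k$ is dense, it is enough to approximate a roof bounded
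by some integer $R$. For a large $L$ take a set whose return time is
$L$ or $L+1$. The visits to this set cut each orbit into blocks of $L$
or $L+1$ points. Number the possible $\zeta_k$-names of blocks by
distinct positive integers, and put $D=LR$. At the last point of each
block, redefine the roof to be $5D$ times the number of the name of
that block. This changes the roof on a set of measure at most $1/L$.

Suppose that $y$ is not among the first $p$ points of its block, which
excludes a set of measure at most $p/L$. Let $S^iy$ be the last point
of the block. Then (\ref{e:R1}) and (\ref{e:R2}) hold. So does
(\ref{e:R3}), if $\Lambda(G)$ is the list of subwords of length $p+1$
of the name numbered $G/(5D)$. The new roof is therefore in $U_k$ when
$L$ is large.

By Baire's theorem $\bigcap_kU_k$ is a dense $G_\delta$ set, and on it
$\hp(\phi)=0$ by Theorem \ref{t:record}. The same argument applies to
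$S^{-1}$, and $r\mapsto r\circ S^{-1}$ is an isometry of the space of
roofs onto itself. Intersecting the two sets completes the proof.
\end{proof}

This gives a characterization of null flows among the flows of positive
entropy. They are the ones that can be made deterministic by
rearranging their excursions.

\begin{corollary}\label{c:null}
Suppose that $\hk(\phi)>0$, and let $0<m(Y)<\infty$. The flow is null
if and only if there is an invertible measurable map $\phi'$, with the
same orbits as $\phi$ and the same first return map on $Y$, such that
both $\phi'$ and its inverse have Parry entropy zero.
\end{corollary}

\begin{proof}
Such a map $\phi'$ preserves $m$ and has positive Krengel entropy. The
two entropies agree when the measure is finite, so $m(E)=\infty$.

Conversely, let $m(E)=\infty$. Normalize $m(Y)=1$, and view $E$ as the
tower over $S=\phi_Y$ with some roof $r$. Take a roof $r'$ from Theorem
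\ref{t:generic}. Its tower $E'$ has infinite measure, since its two
entropies differ. Both $E$ and $E'$ are subsets of the tower with roof
$\max(r,r')$, and their orbits are the traces of the orbits of that
tower. In an ergodic system, any two sets of infinite measure are
related by a measure preserving bijection that moves every point along
its orbit: cut both into pieces of measure one, and match the pieces by
exhaustion. Take such a bijection from $E'\setminus Y$ to
$E\setminus Y$, extend it by the identity on $Y$, and use it to carry
the tower map of $E'$ over to $E$.
\end{proof}

\begin{remark}\label{rk:abramov}
In Theorem \ref{t:generic} the first return map on $Y$ has Parry
entropy $h(S)$, while the tower has Parry entropy zero. Hence Abramov's
formula fails for Parry entropy. Some authors reverse the direction of
time in (\ref{e:parry}); the theorem covers both conventions.
\end{remark}

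\section{Poisson entropy}\label{s:poisson}

To control the Poisson entropy as well, we place the long columns in a
nested fashion. We need a simple estimate first. Let $M\subset Y$ have
return times in $[L,2L]$, so that $1/(2L)\le\nu(M)\le1/L$. An
{\it $M$-block} is an orbit segment that starts in $M$ and ends just
before the next visit to $M$. For a finite partition $\xi$ and a word
$v$, let $B_v\subset M$ be the set of first points of the $M$-blocks
with $\xi$-name $v$. Put
$$
e(\xi,M)=-\sum_v\nu(B_v)\log\nu(B_v).
$$

\begin{lemma}\label{l:blocks}
We have $h(S,\xi)-1/L\le e(\xi,M)\le h(S,\xi)+\delta_\xi(L)$, where
$\delta_\xi(L)$ does not depend on $M$ and tends to $0$ as
$L\to\infty$.
\end{lemma}

\begin{proof}
The sets $B_v$ and $Y\setminus M$ form a partition of entropy at most
$e(\xi,M)+\nu(M)$, whose translates determine $\xi$. This gives the
lower bound.

For the upper bound fix $n$, and condition on the length $\ell$ of the
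block. For each $0\le j<n$, the name of the block is determined by its
first $j$ symbols and by the words of length $n$ that start at the
positions $j,j+n,\ldots$ less than $\ell$. Bound the entropy by the
corresponding sum, and average over $j$. The sets
$S^i(M\cap\{\text{length}=\ell\})$, $0\le i<\ell$, partition $Y$, so
the concavity of entropy yields
$$
e(\xi,M)\le\frac1nH\Bigl(\bigvee_{0\le j<n}S^{-j}\xi\Bigr)
+\frac{n\log|\xi|+2\log(2L)}{L}.
$$
Here $2\log(2L)$ accounts for the entropy of $\ell$ and for
$-\log\nu(M)$. Let $L\to\infty$ and then $n\to\infty$.
\end{proof}

Start with $M_0=Y$, $L_0=G_0=1$ and $D_0=0$. A {\it block tower} is
specified by the following choices, made successively for
$k=1,2,\ldots$.

(a) A finite partition $\xi_k$, for which $M_1,\ldots,M_{k-1}$ are
unions of atoms. The sequence $(\xi_k)$ is required to increase and to
generate the $\sigma$-field of $Y$. We put $h_k=h(S,\xi_k)$.

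(b) An integer $q_k\ge2^{k+2}$, and a set $M_k\subset M_{k-1}$ such
that each $M_k$-block consists of $q_k$ or $q_k+1$ $M_{k-1}$-blocks. We
require that
\begin{equation}\label{e:ek}
e_k:=e(\xi_k,M_k)\le h_k+2^{-k},
\end{equation}
and we put
$$
L_k=q_kL_{k-1},\qquad D_k=(q_k+1)(D_{k-1}+2G_{k-1}).
$$
An $M_k$-block will be called a {\it $k$-block}, and its $\xi_k$-name
its {\it type}. It has at least $L_k$ and fewer than $2L_k$ points. By
Lemma \ref{l:blocks}, (\ref{e:ek}) holds whenever $q_k$ is large
enough.

(c) An integer $G_k\ge k|\xi_k|D_k$, and an integer valued function
$g_k$ of pairs of types of $k$-blocks, with $G_k\le g_k<2G_k$.

The roof is defined by $r(y)=1$ if $Sy\notin M_1$, and by
\begin{equation}\label{e:roof}
r(y)=g_k(v,v')\quad\text{if } Sy\in M_k\setminus M_{k+1},\ k\ge1,
\end{equation}
where $v$ is the type of the $k$-block ending at $y$ and $v'$ is the
type of the $k$-block starting at $Sy$. The type $v$ of a $k$-block
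determines the roof at all points of the block but the last. The sum
$d(v)$ of these values is at most $D_k$, by induction. At the last
point the roof is at least $G_k$. Therefore
\begin{equation}\label{e:wander}
\text{the sets $\phi^{-t}M_k$, $0\le t<G_k$, are disjoint.}
\end{equation}

\begin{theorem}\label{t:poisson}
Every block tower satisfies $\ho(\phi)=\hk(\phi)=h(S)$.
\end{theorem}

\begin{proof}
Let $N$ be a Poisson random measure on $E$ with mean measure $m$, and
call its points particles. For each $k$ define a stationary process by
$$
N_k(t)=\bigl(N(\phi^{-t}B_v)\bigr)_v,\qquad t\in\ZZ,
$$
where $v$ runs over the types of $k$-blocks. It counts the particles
that start a $k$-block of each type at time $t$.

Each set $B_v$ of level $k$ is a finite disjoint union of translates of
the corresponding sets of level $k+1$. Hence the $\sigma$-fields
generated by the processes $N_k$ increase. Every cylinder set of a
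partition $\xi_j$, and so every measurable $B\subset Y$, is a limit in
measure of finite disjoint unions of translates of sets $B_v$. Every
measurable subset of $E$ is a countable disjoint union of translates of
such sets $B$. The $\sigma$-fields therefore increase to that of $N$,
and $\ho(\phi)=\lim_kh(N_k)$, where $h(N_k)$ is the entropy rate.

The entropy of a Poisson random variable with mean $\lambda\le1$ lies
between $-\lambda\log\lambda$ and $-\lambda\log\lambda+2\lambda$. Thus
$h(N_k)\le e_k+2/L_k$, and (\ref{e:ek}) gives $\ho(\phi)\le h(S)$.

For the opposite inequality fix $k<K$. Let $n_K=G_K$ and
$n_j=n_{j+1}+2D_{j+1}$ for $k\le j<K$, so that $n_k\le G_K+4D_K$. Put
$$
Z_j=\bigl(N_j(t),\ 0\le t<n_j\bigr).
$$
By (\ref{e:wander}) all the counts in $Z_K$ are independent. By Lemma
\ref{l:blocks},
\begin{equation}\label{e:top}
H(Z_K)\ge G_Ke_K\ge G_K(h_K-1/L_K).
\end{equation}
We will show that
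\begin{equation}\label{e:step}
H(Z_{j+1}\mid Z_j)\le n_j\bigl(h_{j+1}-h_j+2^{1-j}\bigr),
\qquad k\le j<K.
\end{equation}
Call the sequence of types of the $j$-blocks in a $(j+1)$-block its
{\it coarse type}. Define $Z'_{j+1}$ in the same way as $Z_{j+1}$, but
with coarse types.

An {\it occurrence} is a particle together with a time at which it
starts a $j$-block. The vector $Z_j$ gives the number of occurrences of
each type at each time $0\le t<n_j$; number those with the same time
and type arbitrarily. Consider an occurrence of type $v$ at a time
$0\le t<n_{j+1}+D_{j+1}$. Its {\it candidates} are the occurrences that
have some type $v'$ and take place at time $t+d(v)+g_j(v,v')$. These
times are less than $n_j$, so the number $c$ of candidates is
determined by $Z_j$.

To recover $Z'_{j+1}$ it is enough to say, for each occurrence
considered, whether it is the first in its $(j+1)$-block, and which
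candidate, if any, follows it in that block. Given $Z_j$, this leaves
at most $\prod2(1+c)$ possibilities, the product being over these
occurrences. The times of the candidates of one occurrence differ by
less than $G_j$. By (\ref{e:wander}), at most one candidate belongs to
the same particle as the occurrence itself. For each $t$, the expected
number of pairs formed by an occurrence at time $t$ and a candidate
belonging to another particle is
$\sum_{v,v'}\nu(B_v)\nu(B_{v'})=\nu(M_j)^2$. Since $\log(1+c)\le c$, we
obtain
$$
H(Z'_{j+1}\mid Z_j)\le
n_j\bigl((1+\log2)\nu(M_j)+\nu(M_j)^2\bigr)\le 3n_j/L_j .
$$

Given the number of particles that start a block of a given coarse type
at a given time, their types are independent and have the conditional
law of the type given the coarse type. The coarse type determines the
$\xi_j$-name of the block. By subadditivity, (\ref{e:ek}) and Lemma
\ref{l:blocks},
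\begin{align*}
H(Z_{j+1}\mid Z'_{j+1})&\le n_{j+1}\bigl(e_{j+1}-e(\xi_j,M_{j+1})\bigr)\\
&\le n_j\bigl(h_{j+1}-h_j+2^{-j-1}+1/L_{j+1}\bigr).
\end{align*}
As $4/L_j\le2^{-j}$, the last two estimates give (\ref{e:step}).

It follows from (\ref{e:top}) and (\ref{e:step}) that
$$
H(Z_k)\ge G_K(h_K-1/L_K)-n_k\bigl(h_K-h_k+2^{2-k}\bigr).
$$
By (c) we have $(n_k-G_K)h_K\le4D_K|\xi_K|\le4n_k/K$. Consequently
$$
\frac{H(Z_k)}{n_k}\ge h_k-2^{2-k}-\frac1{L_K}-\frac4K .
$$
Letting $K\to\infty$ gives $h(N_k)\ge h_k-2^{2-k}$, and letting
$k\to\infty$ gives $\ho(\phi)\ge h(S)$.
\end{proof}

We can now show that Parry's inequality is the only relation between
the entropies of Krengel and Parry.

\begin{theorem}\label{t:values}
Let $a,a',b\in[0,\infty]$ with $\max(a,a')\le b$. Let $\psi\ge0$ be a
nondecreasing function on the positive integers such that
$\liminf_n\psi(n)/\log n=0$. There is a tower with
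$\int r\,d\nu=\infty$ and $\int\psi(r)\,d\nu<\infty$ for which
(\ref{e:values}) holds. If $a=a'=0$, then the base can be any $S$ with
$h(S)=b$, and the roof can be chosen to record its entire
$\sigma$-field.
\end{theorem}

\begin{proof}
Reversing time if necessary, assume that $a\le a'$. Let
$S=S_0\times S_1\times S_2$, where $S_0$ and $S_1$ are the left shifts
of two i.i.d. sequences, possibly constant, $S_2$ is ergodic on a
nonatomic space, and
$$
h(S_0)=a,\qquad a+h(S_1)=a',\qquad a'+h(S_2)=b .
$$
Then $S$ is ergodic and $h(S)=b$. Let $\YY^+$ be the $\sigma$-field of
$S_1\times S_2$, and $\YY^-$ that of $S_2$. We have $h(S\mid\YY^+)=a$
and $h(S\mid\YY^-)=a'$.

We construct a block tower with all $M_k\in\YY^-$. For $i=0,1$ let
$\alpha^i_k$ be finite partitions increasing to the $\sigma$-field of
the zeroth coordinate of the $i$th sequence. At step $k$ choose a
finite partition $\zeta^-_k\subset\YY^-$ for which
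$M_1,\ldots,M_{k-1}$ are unions of atoms, in such a way that the
sequence $(\zeta_k^-)$ increases and generates $\YY^-$. Put
$$
\zeta^+_k=\alpha^1_k\vee\zeta^-_k,\qquad
\xi_k=\alpha^0_k\vee\zeta^+_k .
$$
For a large $q_k$, to be specified, take $M_k$ from Rokhlin's lemma for
the first return map of $S_2$ on $M_{k-1}$. With a pair of types
$(v,v')$ associate the $\zeta^+_k$-name given by $v$ and the
$\zeta^-_k$-name given by $v'$. There are at most
$R_k=(|\xi_k|+1)^{4L_k}$ such pairs of names. Number them by distinct
integers in $[0,R_k)$, let $\kappa(v,v')$ be the resulting number, and
put
$$
G_k=5D_kR_k,\qquad g_k(v,v')=G_k+5D_k\,\kappa(v,v').
$$
Then (c) holds.

We have $\log(2G_k)\le C_kL_k$, where $C_k$ depends on $\xi_k$ and on
the earlier steps, but not on $q_k$. Choose a large $n$ with
$\psi(n)\le2^{-k-1}C_k^{-1}\log n$, and let
$q_k=\lfloor(\log n)/(C_kL_{k-1})\rfloor$. If $n$ is large enough, then
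(b) holds, $2G_k\le n$ and $\log n\le2C_kL_k$. Hence
$\psi(2G_k)\le2^{-k}L_k$, and
$$
\int\psi(r)\,d\nu\le\psi(1)+\sum_k\psi(2G_k)\nu(M_k)<\infty .
$$
On the other hand, $\int r\,d\nu\ge G_k/(4L_k)\to\infty$. Theorem
\ref{t:poisson} gives $\hk(\phi)=\ho(\phi)=b$.

We check that $r$ records $\zeta_k^+$ with precision $k$, using $L=L_k$
and $D=D_k$. Suppose that $y$ is not among the first $p$ points of its
$k$-block, and that this block is not the last one in its
$(k+1)$-block. This excludes a set of measure at most
$L_k^{-1/2}+2/q_{k+1}<1/k$. Let $S^iy$ be the last point of the
$k$-block. Then (\ref{e:R1}) holds because $d(v)\le D_k$ for all $v$.
The value $r(S^iy)=g_k(v,v')$ is a multiple of $5D_k$ and determines
the $\zeta_k^+$-name of the block. Taking the list of its subwords of
length $p+1$ gives (\ref{e:R3}). Thus $r$ records $\YY^+$. Reading the
orbits backwards, we see in the same way that the roof $r\circ S^{-1}$
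over $S^{-1}$ records $\YY^-$. By Theorem \ref{t:record},
$\hp(\phi)\le a$ and $\hp(\phi^{-1})\le a'$.

For the lower bounds we use Lemma \ref{l:induce}(ii). The roof is
$\YY^+$-measurable. Letting $\DD$ be generated by $\YY^+$ and the
coordinates of $S_0$ with nonnegative indices, we get $\hp(\phi)\ge a$.
Now let $\DD$ be generated by $\YY^-$ and the coordinates of $S_0$ and
$S_1$ with nonpositive indices. Then $S\DD\subset\DD$. Since
$g_k(v,v')$ involves the sequence of $S_1$ only through the earlier
block, $r\circ S^{-1}$ is $\DD$-measurable. Hence
$\hp(\phi^{-1})\ge H(\DD\mid S\DD)=a'$.

For the last statement, take $S_0$ and $S_1$ trivial.
\end{proof}

\begin{corollary}\label{c:moment}
Let $\psi\ge0$ be nondecreasing. The equality $\hp(\phi)=\hk(\phi)$
holds for all towers with $\int\psi(r)\,d\nu<\infty$ if and only if
$\liminf_n\psi(n)/\log n>0$.
\end{corollary}

\begin{proof}
If the lower limit is positive, then $\int\log r\,d\nu<\infty$.
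Comparing the law of $r$ with the law proportional to $n^{-2}$ shows
that $H(r)<\infty$, and Parry's theorem on quasi-finite maps applies.
If the lower limit is zero, apply Theorem \ref{t:values}.
\end{proof}

\begin{remark}\label{rk:open}
\cite{janvresse:delarue:2012} also ask whether $\hk\le\ho$ always
holds. We do not settle that question. Theorem \ref{t:values} shows
that it cannot be answered by passing through the known inequality
$\hp\le\ho$. The proof of Theorem \ref{t:poisson} relies on the fact
that the height of a long column depends only on the two adjacent
blocks.
\end{remark}

\section{Examples}\label{s:examples}

We illustrate the results with three examples.

\begin{example}\label{ex:coin}
Here is an explicit flow whose Parry entropy depends on the direction
of time. Let $y=(\omega,z)$, where $\omega\in\{0,1\}^\ZZ$ is a sequence
of fair coin tosses and $z$ is an independent dyadic integer with the
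Haar distribution. Let $S$ shift $\omega$ to the left and add $1$ to
$z$. Take $q_k=2^{k+2}$, let $M_k$ be the event that $L_k$ divides $z$,
and put $G_k=5D_k2^{L_k}$. If $k$ is the largest index such that $L_k$
divides $z+1$, set $r(y)=1$ for $k=0$, and
$$
r(y)=5D_k\Bigl(2^{L_k}+\sum_{j=0}^{L_k-1}2^j\omega_{-j}\Bigr)
\quad\text{for } k\ge1 .
$$
Let $\xi_k$ be the partition according to $\omega_0$ and the residue of
$z$ modulo $L_{k-1}$. Then $e_k=\log2+L_k^{-1}\log L_k$, so this is a
block tower. The height of a long column determines the type of the
preceding block. As in the proof of Theorem \ref{t:values}, the roof
records the entire $\sigma$-field, while $r\circ S^{-1}$ depends only
on $z$ and the past tosses. Therefore
$$
\hp(\phi)=0,\qquad \hp(\phi^{-1})=\hk(\phi)=\ho(\phi)=\log2 .
$$
\end{example}

\begin{example}\label{ex:renewal}
Heavy tails alone do not separate the two entropies. Let $S$ be the
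shift of a nonconstant i.i.d. sequence $(y_n)$ of positive integers,
and let $r(y)=y_0$. The tower is the flow of a recurrent renewal
process. Lemma \ref{l:induce}(ii), with $\DD=\sigma(y_n,\,n\ge0)$,
gives $\hp(\phi)=\hk(\phi)=H(y_0)$, whatever the law of $y_0$. In
particular, $y_0$ may have the law of the roof in Example
\ref{ex:coin}.
\end{example}

\begin{example}\label{ex:stable}
For a positive flow, the Rokhlin-Sinai theorem says that completely
positive entropy is equivalent to the Kolmogorov property, that is, to
the existence of a generating admissible $\sigma$-field with a trivial
tail. The corresponding statement fails for null flows. Take $\phi$
from Theorem \ref{t:values} with $a=a'=0$ and $0<b<\infty$. By Theorem
\ref{t:record}(ii), every $\sigma$-finite factor of $\phi$ has Krengel
entropy $b$, and yet every admissible $\sigma$-field is invariant.

The Kolmogorov property reappears in the random processes that this flow
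generates. We use three known facts. When the entropies are finite,
passing to a $\sigma$-finite factor lowers $\hk$ and $\ho$ by the same
amount, and multiplying the measure by $c>0$ multiplies $\ho$ by $c$
(\cite{jmrr:2010}). The Poisson suspension of a conservative ergodic
map preserving an infinite measure has the Kolmogorov property unless
some $\sigma$-finite factor has Poisson entropy zero (\cite{roy:2010}).
By the first fact, all $\sigma$-finite factors of our $\phi$ have
Poisson entropy $b$. By the other two, its suspension with mean measure
$cm$ has the Kolmogorov property for every $c>0$.

Now let $0<\alpha<2$, let $W$ be a symmetric $\alpha$-stable random
measure with control measure $m$, and for a nonzero $f\in L^\alpha(m)$
put
$$
X(n)=\int_E f\circ\phi^n\,dW,\qquad n\in\ZZ .
$$
This process is ergodic by the theorem of \cite{samorodnitsky:2005}. It
is a factor of the suspension of $\phi\times{\rm id}$ on
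$E\times(\mathbb R\setminus\{0\})$, with mean measure proportional to
$m(dx)|s|^{-1-\alpha}ds$. Grouping the marks $s$ into finitely many
intervals bounded away from zero represents that suspension as an
increasing limit of finite products of the suspensions above. The
Kolmogorov property passes to finite products, increasing limits and
factors. The shift on $(X(n))$ is therefore a Kolmogorov automorphism,
although the underlying flow has Parry entropy zero in both directions
of time.
\end{example}

\end{document}
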